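\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
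\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}

\title{Non-special algebraic cycles and endoscopy for inner forms of $\operatorname{GSp}_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Yoshida lifts give rise to Tate classes on the product of a Siegel threefold and a modular curve. Sweeting showed that a special cycle accounts for these classes exactly in the generic case, and obtained Hodge classes otherwise. We construct algebraic cycles for an infinite family of Yoshida lifts which no special cycle detects. These lifts live on the Siegel threefolds of quaternion algebras over $\Q$ split by $\Q(\sqrt{-3})$, and their levels are unbounded. All the cycles have one source. We prove that the Hermitian modular ninefold of $\SU(3,3)$ over the Eisenstein integers is rationally connected, so that its cohomology in degree four is algebraic, and we restrict the Hecke translates of this cohomology.
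\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $D$ be an indefinite quaternion algebra over $\Q$, and let $G=\GU_2(D)$ be the corresponding inner form of $\GSp_4$. Its Shimura varieties $S_K$ are threefolds over $\Q$. Let $\pi_1$ and $\pi_2$ be cuspidal automorphic representations of $\GL_2(\A)$ of weights $4$ and $2$, with a common central character of finite order, and suppose that $\pi_1$ transfers to a representation $\pi_1^D$ of $D^\times(\A)$. Theta lifting from $D^\times\times\GL_2$ produces an endoscopic representation $\Pi=\Pi_D(\pi_1,\pi_2)$ of $G(\A)$, the \emph{Yoshida lift}. Write $H^3(S_K,\C)[\Pi]$ for the span of the classes of the harmonic forms attached to $\Pi$.

These forms have types $(2,1)$ and $(1,2)$, and Kottwitz's conjectures \cite{Ko} predict that the Galois representation on their classes is a multiple of $\rho_{\pi_2}(-1)$. The Tate conjecture therefore calls for a modular curve $Y$ and cycles $Z$ of codimension two on $S_K\times Y$ such that the maps
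\begin{equation}\label{eq:expected}
Z_*:H^1(Y,\C)[\pi_2]\longrightarrow H^3(S_K,\C)
\end{equation}
account for $H^3(S_K,\C)[\Pi]$.

If $D$ is split, then $\Pi$ is the generic member of its $L$-packet, and one may take $Z$ to be a sub-Shimura variety \cite{Le,Sw}. For the non-generic members, Sweeting \cite{Sw} proved that this cycle acts by zero. She constructed Hodge classes in its place and left their algebraicity open. The underlying problem is to find cycles for a functorial transfer when special cycles fail. Our main theorem solves this problem for an infinite family of Yoshida lifts on non-split forms.

\begin{theo}[Theorem \ref{thm:main}]\label{intro:main}
Suppose that $D$ is a division algebra, and that:
\begin{enumerate}
\item[(H1)] no prime $p\equiv1\pmod 3$ ramifies in $D$;
\item[(H2)] at each prime ramified in $D$, $\pi_1$ is a discrete series and $\pi_2$ is not;
\item[(H3)] $\pi_1$ and $\pi_2$ do not both have complex multiplication by $\Q(\sqrt{-3})$.
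\end{enumerate}
Then $H^3(S_K,\C)[\Pi]\neq0$ for small $K$. For every neat $K$, there are a projective modular curve $Y$ and algebraic cycles $Z_1,\dots,Z_s$ of codimension two on $(S_K\times Y)_{\overline\Q}$ such that
\[
H^3(S_K,\C)[\Pi]\subset\sum_i Z_{i*}H^1(Y,\C)[\pi_2].
\]
\end{theo}

For example, $D$ may have discriminant $6$, with $\pi_1$ the newform of weight $4$ and level $6$, and $\pi_2$ attached to any elliptic curve over $\Q$ of conductor prime to $6$. Every $\pi_2$ occurs in the theorem for infinitely many $D$.

\begin{coro}\label{intro:tate}
Under the same hypotheses, $H^3(S_K,\C)[\Pi]$ is supported on a divisor, as the generalized Hodge conjecture predicts. Moreover, fix an isomorphism $\C\simeq\overline\Q_\ell$, and let $C$ be a smooth projective curve over a number field $k$. Then every $\Gal(\overline\Q/k)$-invariant class in
\[
H^3(S_{K,\overline\Q},\overline\Q_\ell)[\Pi]\otimes H^1(C_{\overline\Q},\overline\Q_\ell)(2)
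\]
is a linear combination of classes of cycles on $S_K\times C$ defined over $k$.
\end{coro}

The cycles in Theorem \ref{intro:main} cannot be taken to be special:

\begin{theo}[Theorem \ref{thm:special}]\label{intro:special}
For every special surface $\iota:Z\to S_K$, the space $\iota_*H^1(Z,\C)$ is orthogonal to $H^3(S_K,\C)[\Pi]$.
\end{theo}

\begin{rmk*}
Theorem \ref{intro:main} does not include the non-generic lifts on the split group, so the algebraicity of the particular Hodge classes in \cite{Sw} remains open. We also treat only the base field $\Q$ and constant coefficients. These limits, and (H1), arise because all our cycles come from a single variety.
\end{rmk*}

\subsection*{Overview of the proofs}
Let $\cH$ be the Hermitian upper half-space of degree three, and let $\Gamma$ be the special Hermitian modular group of degree three over the Eisenstein integers.

\begin{theo}[Theorems \ref{thm:rc} and \ref{thm:alg}]\label{intro:rc}
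A smooth projective model of the ninefold $\Gamma\backslash\cH$ is rationally connected. For any neat normal congruence subgroup $\Gamma'\subset\Gamma$, every $\Gamma$-invariant class in $H^4(\Gamma'\backslash\cH,\Q)$ is algebraic.
\end{theo}

\subsubsection*{Proof of Theorem \ref{intro:rc}}
Rational connectedness can be tested by the vanishing of holomorphic tensors. We restrict the leading Taylor coefficient of such a tensor to a copy of $X_0(3)$ built from the lattice $E_6$. This gives an elliptic modular form which vanishes at the cusps to higher order than the valence formula allows. Algebraicity then follows from the decomposition of the diagonal of Bloch and Srinivas.

\subsubsection*{Proof of Theorem \ref{intro:main}}
Although Theorem \ref{intro:rc} concerns one level, the algebraic classes form a Hecke submodule. We construct a non-tempered representation of $\UU(3,3)$ in $H^4$, as the theta lift of a character of $\UU(1,1)$, and show that it has a vector of level one. Hence it consists entirely of algebraic classes. We restrict these classes along
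\[
\UU_2(D)\times\SL_2\subset\SU(2,2)\times\SU(1,1)\subset\SU(3,3).
\]
A seesaw identity expresses their pairing with $\Pi^\vee\boxtimes\pi_2$ as a toric period of the product of a form in $\pi_1^D$ and a form in $\pi_2^\vee$. This period is nonzero by a simultaneous non-vanishing theorem for anticyclotomic twists of $7$-power conductor.

\subsection*{Comparison with previous work}
The idea of restricting a non-tempered class from a larger Shimura variety, and testing it by a seesaw, is due to Ichino and Prasanna \cite{IP}. Sweeting \cite{Sw} applied it to Yoshida lifts using $\GSp_6$, and our use of Howe's harmonics in \S\ref{sec:proof} follows hers. In both papers the method produces Hodge classes. Ichino and Prasanna observe that proving algebraicity seems to require cycles which do not come from sub-Shimura varieties. The new step here is to choose the larger group so that birational geometry supplies such cycles. For the representation theory of inner forms of $\GSp_4$, see \cite{GTa,RW}; we use no endoscopic classification or multiplicity formula.

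The proof of Theorem \ref{intro:rc} adapts the restriction technique of Poor and Yuen \cite{PY} from scalar Siegel modular forms to tensors and their jets. The statement was suggested by the Prym construction for cyclic triple covers in genus four \cite{Fab,BV}, which concerns a finite quotient of our ninefold. The Schwartz form in \S\ref{sec:nontempered} is a non-holomorphic pullback of a holomorphic theta form of the kind studied in \cite{An}. In \S\ref{sec:toric} we combine Galois conjugation with equidistribution, following Rohrlich \cite{Ro} and Cornut--Vatsal \cite{CV}.

\subsection*{Arithmetic implications}
Weissauer \cite{We} proposed using Shimura curves on Siegel threefolds to construct Selmer classes for elliptic curves. Abel--Jacobi maps commute with algebraic correspondences. So if $\pi_2$ comes from an elliptic curve, the classes obtained from null-homologous one-cycles through the correspondences of Theorem \ref{intro:main} are Kummer classes of algebraic points. A Hodge class in place of $Z_i$ would not by itself give this conclusion.

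\subsection*{Organization of the paper}
Conventions are fixed in \S\ref{sec:prelim}. Theorem \ref{intro:rc} is proved in \S\ref{sec:ninefold}, and the non-vanishing of toric periods in \S\ref{sec:toric}; these two sections are independent of each other. In \S\ref{sec:yoshida} we define $\Pi$ and prove Theorem \ref{intro:special}. The algebraic classes on $\UU(3,3)$ are constructed in \S\ref{sec:nontempered}. Theorem \ref{intro:main} and Corollary \ref{intro:tate} are deduced in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Basic notations}
\subsubsection{}
Put $\delta=\sqrt{-3}$, $E=\Q(\delta)\subset\C$, $\zeta=e^{2\pi i/3}$ and $\cO=\Z[\zeta]$. Write $e(x)=e^{2\pi ix}$, and let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty=e$. For a $\Q$-group $H$, put $[H]=H(\Q)\backslash H(\A)$. The upper half-plane is $\fh$, the conjugate transpose of a matrix $x$ is $x^*$, and $\Nm$ is the norm of $E$ or of a quaternion algebra. A class in the complex cohomology of a smooth variety is \emph{algebraic} if it is a $\C$-linear combination of cycle classes.

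\subsubsection{}
Let $T=(\operatorname{Res}_{E/\Q}\Gm)/\Gm$. Since $\cO$ is a principal ideal domain with six units, there is a unique unramified Hecke character $\mu$ of $E$ with
\[
\mu_\infty(t)=(t/|t|)^{-6}.
\]
It is a character of $[T]$.

\subsubsection{}
Throughout, $D$, $\pi_1$ and $\pi_2$ are as in Theorem \ref{intro:main}. By (H1) we may fix an embedding $E\subset D$; we also fix an embedding $E\subset\Mat_2(\Q)$. For either algebra $B$, we have $\UU(1)\subset\C^\times\subset B^\times(\R)$. A vector has \emph{weight} $w$ if $t\in\UU(1)$ acts on it by $t^w$. Weights for $\SO(2)\subset\SL_2(\R)$ are normalized to be positive on holomorphic forms.

\subsection{The Weil representation}
\subsubsection{}
Let $(V,q)$ be a quadratic space over $\Q$ of dimension $2n$, with $n$ even and with square discriminant. The Weil representation $\omega$ of $\operatorname{O}(V)(\A)\times\SL_2(\A)$ on the Schwartz space $\cS(V(\A))$ extends to pairs $(g,h)$, where $g$ is a similitude of multiplier $\nu=\det h$, by
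\[
\omega(g,\diag(1,\nu))\phi(y)=|\nu|^{-n/2}\phi(g^{-1}y).
\]
The scalar pairs $(z,z)$ act trivially. The kernel $\theta(g,h;\phi)=\sum_{y\in V}\omega(g,h)\phi(y)$ is invariant on the left under rational pairs. These are the conventions of \cite[\S4]{Sw}.

\subsection{Cohomology of Siegel threefolds}
\subsubsection{}\label{sss:cusp}
Let $K$ be neat, and let $H^3_{\rm cusp}(S_K)$ be the space of cuspidal harmonic $3$-forms. It injects into $H^3(S_K,\C)$, and the pairing $\int\alpha\wedge\alpha'$ on it is perfect. Rapidly decreasing forms compute compactly supported cohomology, so the integral of a closed cusp form against a closed form of moderate growth computes the Poincar\'e pairing \cite{Bo}.

The image in $H^3(S_K,\C)$ of the cohomology of a smooth compactification is $H^3_{\rm cusp}(S_K)$. Indeed, this image is the lowest weight part. It is therefore also the image of the intersection cohomology of the minimal compactification, which is $L^2$ cohomology \cite{Lo,SS} and is computed by the discrete spectrum \cite{BC}. The only unitary representations of $\Sp_4(\R)$ with cohomology in degree three are discrete series \cite{VZ}. Finally, a discrete automorphic representation which is tempered at infinity is cuspidal \cite{Wl}.

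\subsubsection{}
The forms of types $(2,1)$ and $(1,2)$ come from the generic discrete series of $\GSp_4(\R)$ with trivial central character and the infinitesimal character of the trivial representation. Its restriction to $\Sp_4(\R)$ has two constituents, with lowest $\UU(2)$-types $(3,-1)$ and $(1,-3)$. We call it simply the \emph{generic discrete series}. For $\GL_2(\R)$ this phrase will mean the discrete series of weight two.

\section{Cohomology of a Hermitian modular ninefold}\label{sec:ninefold}
\subsection{Rational connectedness}
\subsubsection{}
Let $J=\left(\begin{smallmatrix}0&1_3\\-1_3&0\end{smallmatrix}\right)$, and put
\[
\Gamma=\{g\in\SL_6(\cO):g^*Jg=J\},\qquad
\cH=\{Z\in\Mat_3(\C):(Z-Z^*)/2i>0\}.
\]
An element $g=\left(\begin{smallmatrix}g_1&g_2\\g_3&g_4\end{smallmatrix}\right)$ acts by $Z\mapsto(g_1Z+g_2)(g_3Z+g_4)^{-1}$. The differential of this map is
\begin{equation}\label{eq:differential}
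dZ\longmapsto(Zg_3^*+g_4^*)^{-1}\,dZ\,(g_3Z+g_4)^{-1}.
\end{equation}
Choose $w>0$ such that the modular forms with automorphy factor $\det(g_3Z+g_4)^w$ embed the minimal compactification $X^*$ of $X=\Gamma\backslash\cH$ in projective space. Let $\widetilde X\to X^*$ be a projective resolution, and let $\mathcal L$ be the pullback of the hyperplane bundle. It is a big line bundle.

\begin{lemma}\label{lem:lattice}
There are positive definite Hermitian matrices $P,P'\in\Mat_3(\cO)$ with $PP'=3$, and vectors $v_i,v_i'\in\cO^3$, such that
\[
2P=\sum_{i=1}^{9}v_iv_i^*,\qquad 4P'=\sum_{i=1}^{12}v_i'v_i'^*,
\]
and such that the terms of each sum span $\Mat_3(\C)$.
\end{lemma}
\begin{proof}
The lattice $\Lambda=\{x\in\cO^3:x_1+x_2+x_3\in\delta\cO\}$ has index $3$ in $\cO^3$. Let the columns of a matrix $\gamma$ be an $\cO$-basis of $\Lambda$. Then $P'=\gamma^*\gamma$ has determinant $3$, so $P=3P'^{-1}$ is integral.

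The nine vectors $x=e_a-\zeta^je_b$, with $a<b$ and $j\in\Z/3$, lie in $\Lambda$ and satisfy $\sum xx^*=6$. The twelve vectors $x'=e_a$ and $x'=(1,\zeta^j,\zeta^k)^t/\delta$ pair integrally with $\Lambda$ and satisfy $\sum x'x'^*=4$. Take $v=\gamma^{-1}x$ and $v'=\gamma^*x'$.

Let $e_{ab}$ be the matrix units. By Fourier inversion in $j$, the span of the $xx^*$ contains $e_{aa}+e_{bb}$, $e_{ab}$ and $e_{ba}$ for all $a<b$, so it is everything. The span of the $x'x'^*$ contains the $e_{aa}$. It also contains the other $e_{ab}$, because the six off-diagonal entries are given by distinct nontrivial characters of $(j,k)$.
\end{proof}

\begin{prop}\label{prop:tensors}
Let $m,k\geq1$. If $H^0(\widetilde X,(\Omega^1)^{\otimes m}\otimes\mathcal L^k)\neq0$, then $m\leq12wk$.
\end{prop}
\begin{proof}
A meromorphic map from a complex manifold to $\widetilde X$ is holomorphic outside codimension two. By Hartogs' theorem, a nonzero section therefore pulls back to a nonzero holomorphic tensor $\Phi$ of order $m$ on $\cH$, with
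\[
g^*\Phi=\det(g_3Z+g_4)^{wk}\,\Phi\qquad(g\in\Gamma).
\]
View $\Phi$ as a vector-valued function, using the linear coordinates of $\Mat_3(\C)$. Let $j\geq0$ be its order of vanishing along the curve $\tau\mapsto\tau P$, $\tau\in\fh$. Let $\Psi(\tau)$ be the collection of its $j$th partial derivatives at $\tau P$. Then $\Psi\neq0$. Since the lower derivatives vanish on the curve, $\Psi$ transforms as a tensor of order $m+j$.

For $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma_0(3)$, the matrix $\left(\begin{smallmatrix}a&bP\\cP^{-1}&d\end{smallmatrix}\right)$ lies in $\Gamma$ and acts on the curve in the usual way. Its differential \eqref{eq:differential} at $\tau P$ is the scalar $(c\tau+d)^{-2}$. Thus each coordinate of $\Psi$ transforms under $\Gamma_0(3)$ with weight
\[
\kappa=2(m+j)+3wk.
\]

We now bound $\Psi$ at the cusp $\infty$. Define $\rho:\fh^9\to\cH$ by $\rho(\tau_1,\dots,\tau_9)=\sum\tau_iv_iv_i^*$, and put $q_i=e(\tau_i)$. Translation by $v_iv_i^*$ belongs to $\Gamma$. By the Koecher principle, modular forms pull back to holomorphic functions of $(q_i)$ on the unit polydisc $\Delta^9$. As $\rho$ is a submersion, it induces a meromorphic map from $\Delta^9$ to $\widetilde X$. Where this map is holomorphic, the pullback of $\mathcal L$ is the sheaf of ideals generated by the modular forms of weight $w$. Hence $\rho^*\Phi$ extends holomorphically to $\Delta^9$:
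\[
\rho^*\Phi=\sum_I a_I(q)\,dq_{i_1}\otimes\cdots\otimes dq_{i_m}.
\]
The $a_I$ vanish to order at least $j$ along the diagonal $q_1=\dots=q_9=t$. We have $dq_i=2\pi iq_i\,d\tau_i$ and $\partial/\partial\tau_i=2\pi iq_i\,\partial/\partial q_i$. So, in the coordinates $\tau_i$, all $j$th derivatives of $\rho^*\Phi$ are $O(|t|^{m+j})$ on the diagonal. The map $\rho$ is the restriction of a surjective linear map, and it sends $(\tau/2,\dots,\tau/2)$ to $\tau P$. Therefore $\Psi$ vanishes to order at least $(m+j)/2$ in the parameter $e(\tau)$.

The element $J\in\Gamma$ carries $\tau P$ to $\tau'P'$, where $\tau'=-1/(3\tau)$. By \eqref{eq:differential}, $\tau^\kappa\Psi(\tau)$ is a constant linear transform of the $j$th derivatives of $\Phi$ at $\tau'P'$. The same argument with the twelve vectors $v_i'$ shows that $\Psi$ vanishes to order at least $(m+j)/4$ in the parameter $e(\tau')$ at the cusp $0$.

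Since $\Gamma_0(3)$ has index $4$, the valence formula for a nonzero coordinate of $\Psi$ gives
\[
\frac{m+j}2+\frac{m+j}4\leq\frac\kappa3=\frac{2(m+j)}3+wk.
\]
Thus $m+j\leq12wk$.
\end{proof}

\begin{thm}\label{thm:rc}
The variety $\widetilde X$ is rationally connected.
\end{thm}
\begin{proof}
By \cite[Criterion 1.1]{CDP}, a projective manifold is rationally connected if no invertible subsheaf $\mathcal F\subset\Omega^p$, with $p\geq1$, is pseudoeffective. If $\mathcal F$ were pseudoeffective, then $\mathcal F^{13w}\otimes\mathcal L$ would be big, and its $k$th power would have a nonzero section for some $k\geq1$. This contradicts Proposition \ref{prop:tensors} with $m=13wpk$.
\end{proof}

\subsection{Algebraic classes in degree four}
\begin{lemma}\label{lem:H4}
Let $X'=\Gamma'\backslash\cH$, where $\Gamma'$ is a neat congruence group commensurable with $\Gamma$. Then $H^4(X',\C)$ equals the $L^2$ cohomology in degree four, and the mixed Hodge structure on $H^4(X',\Q)$ is pure of type $(2,2)$.
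\end{lemma}
\begin{proof}
The boundary of the minimal compactification has dimension $4$ and codimension $5$. Hence $H^4(X')$ equals intersection cohomology, and so equals $L^2$ cohomology \cite{Lo,SS}.

The cohomological unitary representations of $\SU(3,3)$ are indexed by ordered decompositions $(3,3)=\sum(p_i,q_i)$. Their cohomology lies in bidegrees $(R^++k,R^-+k)$ with $k\geq0$, where $R^+=\sum_{i<j}p_iq_j$ and $R^-=\sum_{i>j}p_iq_j$ \cite{VZ}. If $R^++R^-=9-\sum p_iq_i$ is at most $4$, then $(R^+,R^-)$ is $(0,0)$, $(3,0)$, $(0,3)$ or $(2,2)$. So every class in $H^4(X',\C)$ is represented by a closed $(2,2)$-form.

Five general hyperplanes cut out a smooth projective fourfold in the minimal compactification which misses the boundary. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}, $H^4(X')$ injects into the cohomology of this fourfold. Its image has type $(2,2)$.
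\end{proof}

\begin{thm}\label{thm:alg}
If in addition $\Gamma'$ is a normal subgroup of $\Gamma$, then every class in $H^4(X',\C)^\Gamma$ is algebraic.
\end{thm}
\begin{proof}
Let $x$ be a rational invariant class. Choose a dense Zariski open subset $X^\circ\subset X$ over which $X'$ is \'etale and $\widetilde X\to X^*$ is an isomorphism. Over it, $x$ descends to a class in $H^4(X^\circ,\Q)$. This class has weight $4$ by Lemma \ref{lem:H4}, so it extends to $\widetilde X$.

Theorem \ref{thm:rc} gives $\operatorname{CH}_0(\widetilde X)=\Z$. By the decomposition of the diagonal \cite{BS}, every rational class of positive degree on $\widetilde X$ vanishes on a dense Zariski open subset. So $x$ vanishes on such a subset of $X'$.

By Lemma \ref{lem:H4} and the semisimplicity of polarizable Hodge structures, $x$ extends to a Hodge class on a smooth compactification of $X'$. This extension is supported on a divisor. It is therefore the Gysin image of a Hodge class of degree two on a resolution of that divisor \cite[Corollaire 8.2.8]{De}. The Lefschetz theorem on $(1,1)$-classes finishes the proof.
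\end{proof}

\section{Toric periods}\label{sec:toric}
\subsection{Simultaneous non-vanishing}
\begin{prop}\label{prop:toric}
Let $(\tau,\tau')$ be $(\pi_1^D,\pi_2^\vee)$ or $((\pi_1^D)^\vee,\pi_2)$, and allow any embedding $E\subset\Mat_2(\Q)$. Let $w,w'$ be even integers with $|w|\geq4$ and $|w'|\geq2$. Let $\mu'$ be a character of $[T]$ with $\mu'_\infty(t)=(t/|t|)^{-w-w'}$. Then there are $f\in\tau$ and $f'\in\tau'$, of weights $w$ and $w'$, such that
\[
\int_{[T]}\mu'(t)f(t)f'(t)\,dt\neq0.
\]
\end{prop}

The proof occupies the rest of this section.

\subsubsection{}
Let $C_p$ be the maximal compact subgroup of $T(\Q_p)$, and let $\widetilde C_p$ be its preimage in $E_p^\times$. Since $E$ has class number one, $T(\A)=T(\Q)T(\R)\prod_pC_p$. Moreover $T(\Q)\cap\prod_pC_p$ is cyclic of order six. The prime $7$ splits in $E$, and $C_7\simeq\Z_7^\times$ is the product of this cyclic group with $U=1+7\Z_7$. Hence
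\begin{equation}\label{eq:torus}
[T]\simeq T(\R)\times\prod_{p\neq7}C_p\times U.
\end{equation}
At $7$, identify both quaternion algebras with $\Mat_2(\Q_7)$ so that $E_7$ is the diagonal. Put $a(u)=\diag(u,1)$ and $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, and lift $U$ to $a(U)$.

\subsubsection{}\label{sss:vectors}
Choose $v_\infty\in\tau_\infty$ and $v'_\infty\in\tau'_\infty$ of weights $w$ and $w'$. For $p\neq7$, choose $\widetilde C_p$-eigenvectors $v_p\in\tau_p$ and $v_p'\in\tau_p'$, spherical for almost all $p$, whose characters have product $\mu_p'^{-1}$.

To see that this is possible, consider the characters of $\widetilde C_p$ compatible with the central character. At a split prime they all occur, by the Kirillov model. At a non-split prime, all of them occur in an irreducible principal series, and all but finitely many occur in a discrete series of $\GL_2(\Q_p)$ \cite{Tu,Sa}. By (H2), $\tau'_p$ is a principal series whenever $D_p$ is not split.

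For $v\in\tau_7$, let $f_v\in\tau$ be the form $v\otimes v_\infty\otimes\bigotimes_{p\neq7}v_p$. Define $f'_v\in\tau'$ in the same way. For either quaternion algebra $B$, let $B^+\subset B^\times(\A)$ be the index two subgroup of elements with norm in $\Q^\times\Nm\A_E^\times$. We may assume that
\begin{equation}\label{eq:plus}
f_v\text{ and }f'_v\text{ are not identically zero on the respective groups }B^+,\text{ for all }v\neq0.
\end{equation}
Indeed, the vectors $v$ for which $f_v$ vanishes on $B^+$ form a $\GL_2(\Q_7)$-submodule. If it is nonzero, then $\tau$ has complex multiplication by $E$. By (H3), $\tau'$ does not, so the condition on $f'_v$ holds for all choices. Take an inert prime $p$ at which all the data are unramified. The $\widetilde C_p$-eigenvectors span $\tau_p$, and $B_p^\times\not\subset B^+$. So another choice of $v_p$ gives \eqref{eq:plus}, and we change $v'_p$ to match. The same argument applies with $\tau$ and $\tau'$ exchanged.

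\subsubsection{}
Let $\kappa$ be a character of $U$. By \eqref{eq:torus}, there is a unique Hecke character $\chi_\kappa$ of $E$ which extends the central character of $\tau$, the eigencharacters of $v_\infty$ and the $v_p$, and $\kappa$. Call $\kappa$ \emph{good} for $\tau$ if the functional $f\mapsto\int_{[T]}f\chi_\kappa^{-1}$ is nonzero on $\tau$. Define $\chi'_\kappa$ and goodness for $\tau'$ likewise.

\begin{lemma}\label{lem:good}
All but finitely many $\kappa$ are good for $\tau$, and likewise for $\tau'$.
\end{lemma}
\begin{proof}
The two cases are identical. By Waldspurger's theorem \cite{Wa,YZZ}, the functional is nonzero exactly when the local $\chi_\kappa$-equivariant functionals exist and $L(\frac12,\tau_E\otimes\chi_\kappa^{-1})\neq0$. The local functionals exist by construction.

The $L$-value is a critical value of the convolution of a newform with a theta series of larger weight $|w|+1$. By Shimura's algebraicity theorem \cite{Sh}, its vanishing is preserved when both forms are conjugated by an automorphism of $\C$. So goodness is invariant under conjugation of $\kappa$ over a fixed number field. Choose $s\geq1$ such that the image of the $7$-adic cyclotomic character of this field contains $1+7^s\Z_7$. If $\kappa$ has conductor $7^{m+s}$ with $m\geq s$, then its conjugates include every character with the same restriction to $U_m=1+7^m\Z_7$. If such a $\kappa$ is not good, Fourier expansion on \eqref{eq:torus} therefore gives
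\begin{equation}\label{eq:vanish}
f_v|_{\A_E^\times}=0\quad\text{whenever $a(U_m)$ acts on $v$ through $\kappa$.}
\end{equation}

Suppose that infinitely many $\kappa$ are not good. The formula $\varrho(x)=\kappa(1+7^mx)$ defines a character of $\Z_7/7^s\Z_7$, so a single $\varrho$ arises from such $\kappa$ for infinitely many $m$. By the Kirillov model, there is $v_0\neq0$ in $\tau_7$ with $n(x)v_0=\varrho(x)v_0$ for $x\in\Z_7$. Let $K_j$ be a principal congruence subgroup of level $7^j$, $j\geq1$, fixing $v_0$. Put $g_m=n(1)a(7^m)$. The identity
\[
a(1+7^mx)\,g_m=g_m\,n(x)\,a(1+7^mx)
\]
shows that \eqref{eq:vanish} applies to $v=g_mv_0$ for infinitely many $m\geq j$. The Iwahori factorization gives $n(1)K_ja(7^m)\subset a(U_j)g_mK_j$. Hence the functions
\[
F_m(x)=\int_{K_j}|f_{v_0}|^2(xk\,a(7^m))\,dk
\]
vanish at $x=n(1)$ for infinitely many $m$.

Consider these functions on the finite volume space $B^\times(\Q)\A^\times\backslash B^+$. By strong approximation, the $\SL_2(\Q_7)$-invariant $L^2$ functions are spanned by the characters of order at most two which factor through the norm. The function $|f_{v_0}|^2$ is right invariant under $\C^\times$ and under $\widetilde C_p$ for $p\neq7$. By \eqref{eq:torus}, and because $U$ is a pro-$7$ group, only the trivial character has this invariance. So the projection of $|f_{v_0}|^2$ to the $\SL_2(\Q_7)$-invariants is a constant, which is positive by \eqref{eq:plus}.

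By the Howe--Moore theorem on decay of matrix coefficients, $F_m$ converges weakly to a positive constant. The $F_m$ are right invariant under a fixed compact open subgroup, and they have uniformly bounded derivatives at infinity. Hence they converge pointwise. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:toric}]
By Lemma \ref{lem:good}, there are $\kappa$ good for $\tau$ and $\kappa'$ good for $\tau'$ with $\kappa\kappa'\mu'|_U=1$. Then $\chi_\kappa\chi'_{\kappa'}\mu'=1$. Take forms with nonzero periods, and project them to the corresponding eigenspaces of $\UU(1)\times\widehat\cO^\times$. The resulting forms $f$ and $f'$ have weights $w$ and $w'$. Since $\A_E^\times=E^\times\C^\times\widehat\cO^\times$, their restrictions to $\A_E^\times$ are nonzero multiples of $\chi_\kappa$ and $\chi'_{\kappa'}$. The integrand is thus a nonzero constant.
\end{proof}

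\section{Yoshida lifts on $\GU_2(D)$}\label{sec:yoshida}
\subsection{Similitude theta lifting}
\subsubsection{}
We treat two quadratic spaces together:
\[
B_1=V_1=\Mat_2(\Q),\quad q=\det;\qquad\qquad B_2=D,\quad V_2=D^2,\quad q(x,y)=\tr(x\bar y).
\]
For $r=1,2$, the space $V_r$ is a left $B_r$-module. Let $G_r$ be the group of $B_r$-linear similitudes, with multiplier $\nu$, and let $G_r^1=\ker\nu$. Then $G_1=\GL_2$ and $G_2=G$. Put
\[
H_r=B_r^\times\times\GL_2,\qquad H_r^0=\{(b,h)\in H_r:\Nm b=\det h\}.
\]
The triples $(g,b,h)\in G_r\times H_r$ with $\nu(g)\Nm b=\det h$ act on $\cS(V_r(\A))$ through $\omega(gb,h)$.

\subsubsection{}\label{sss:lifts}
For a cusp form $f$ on $H_r(\A)$ which is invariant under the diagonal $\A^\times$, and a cusp form $\alpha$ on $G_r(\A)$, define
\[
\theta_\phi(f)(g)=\int_{[H_r^0/\Gm]}\theta(g,x_0x;\phi)f(x_0x)\,dx_0,\qquad
\theta_\phi(\alpha)(x)=\int_{[G_r^1]}\theta(g_1g,x;\phi)\alpha(g_1g)\,dg_1.
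\]
Here $(g,x)\in G_r(\A)\times H_r(\A)$ is any pair satisfying the similitude condition. The two lifts are adjoint for the bilinear Petersson pairings. The \emph{Yoshida lift} $\Pi$ is the span of the $\theta_\phi(f)$ for $r=2$ and $f\in(\pi_1^D)^\vee\boxtimes\pi_2$. We shall not need to know that it is irreducible.

For $r=1$, Shimizu's theorem \cite{Sz} says that the lift of $\pi_2^\vee$ from the variable $h$ to the variables $(g,b)$ is $\pi_2^\vee\boxtimes\pi_2^\vee$. By adjointness, the lift of $\pi_2$ from $G_1$ to $H_1$ has nonzero projection to $\pi_2^\vee\boxtimes\pi_2$.

\begin{prop}\label{prop:yoshida}
The space $\Pi$ is nonzero and cuspidal. The archimedean component of each of its constituents is the generic discrete series.
\end{prop}
\begin{proof}
Up to conjugacy, $G$ has one proper rational parabolic subgroup. Its unipotent radical consists of the maps $(x,y)\mapsto(x+yc,y)$ with $\tr c=0$. Apply the partial Fourier transform $\phi\mapsto\widehat\phi$ which replaces $x$ by a dual variable $y'$. Then $H_2^0$ acts linearly, by $(y,y')\mapsto b^{-1}(y,y')h$. The element $c$ acts by $\psi(\pm\tr(c\bar y'y))$. So the Fourier coefficients of the kernel are its partial sums over the fibres of
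\[
m(y,y')=\bar yy'-\bar y'y.
\]

If $m(y,y')=0$, then $y$ and $y'$ are linearly dependent over $\Q$. The stabilizer of $(y,y')$ then has a normal subgroup which is either $\SL_2$ or a nontrivial unipotent subgroup of $\SL_2$. These orbits contribute zero because $\pi_2$ is cuspidal. Hence $\Pi$ is cuspidal.

The fibre $m=2\delta$ is the single closed orbit of $(1,\delta)$. The stabilizer of this point is $E^\times$, embedded in $\GL_2$ by means of the basis $1,\delta$. By unfolding, the corresponding Fourier coefficient is nonzero for some $\phi$, provided that $\int_{[T]}f_1f_2\neq0$ for some $f_1\in(\pi_1^D)^\vee$ and $f_2\in\pi_2$. This holds by Proposition \ref{prop:toric}, with $(w,w')=(4,-4)$ and $\mu'=1$.

At the real place the dual pair is $(\Sp_4(\R),\operatorname{O}(2,2))$. The local lift of the discrete series of weights $4$ and $2$ is the generic discrete series \cite{HK}, \cite[\S5]{Sw}. The last claim follows from local-global compatibility.
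\end{proof}

\subsection{Periods along special surfaces}
\begin{thm}\label{thm:special}
Let $\iota:Z\to S_K$ be a special surface. Then $\iota^*\alpha$ pairs to zero with $H^1(Z,\C)$ for every $\alpha\in H^3(S_K,\C)[\Pi]$.
\end{thm}
\begin{proof}
The group $G^1_2$ is the spin group of the five-dimensional space of self-adjoint $D$-linear endomorphisms of $V_2$ with trace zero. Special surfaces come from the stabilizers of elements $v$ whose square is a positive rational number. If this number is not a square, then the stabilizer is $\Q$-simple of real rank two, and $H^1(Z,\C)=0$.

Otherwise $V_2=V'\oplus V''$ is an orthogonal sum of two $D$-lines. The stabilizer is $D^1\times D^1$, acting by right multiplication. By the K\"unneth formula and symmetry, it suffices to show that
\[
\int_{[D^1\times D^1]}\theta_{\phi'\otimes\phi''}(f_1\otimes f_2)(g',g'')\,\beta(g')\,dg'dg''
=\int_{[H_2^0/\Gm]}\theta_{\phi'}(\beta)\,\theta_{\phi''}(1)\,(f_1\otimes f_2)
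\]
vanishes, where $\beta$ has the Casimir eigenvalue of weight two. Unfolding gives, for any $\phi\in\cS(D(\A))$ and $b\in D^1(\A)$,
\[
\int_{[D^1]}\sum_{x\in D}\phi(b^{-1}xg)\,dg
=\operatorname{vol}([D^1])\phi(0)+\sum_{x\in D^\times/D^1}\int_{D^1(\A)}\phi(xg)\,dg.
\]
So $\theta_{\phi''}(1)$ is invariant under $D^1(\A)\subset H_2^0(\A)$. The Casimir operators for left and right multiplication agree, so $\theta_{\phi'}(\beta)$ has the Casimir eigenvalue of weight two in the variable $b$. But $f_1$ has that of weight four. The integral over $b\in[D^1]$ is therefore zero.
\end{proof}

\section{Non-tempered theta lifts on $\UU(3,3)$}\label{sec:nontempered}
\subsection{A closed Schwartz form}
\subsubsection{}
Let $V$ be a split Hermitian space over $E$, of even dimension $n$. It is a quadratic space over $\Q$ with $q(y)=\langle y,y\rangle$. Choose coordinates on $V(\R)=\C^n$ in which $q(y)=y^*Qy$ with $Q=\diag(1_{n/2},-1_{n/2})$. The symmetric space $\cD_V$ is the set of positive definite Hermitian matrices $M$ with $MQM=Q$. For $(M,z)\in\cD_V\times\fh$ with $z=u+iv$, put $A=uQ+ivM$. Define an $n$-form on $\cD_V\times\fh$, with values in $\cS(V(\R))$, by
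\begin{equation}\label{eq:form}
\varphi_V(y)=e(y^*Ay)\,\eta_1\wedge\cdots\wedge\eta_n,\qquad(\eta_1,\dots,\eta_n)=y^*dA.
\end{equation}

\begin{prop}\label{prop:form}
\begin{enumerate}
\item The form $\varphi_V$ is closed.
\item The restriction of $\varphi_{V'\oplus V''}$ to $\cD_{V'}\times\cD_{V''}\times\fh$ is a nonzero multiple of $\varphi_{V'}\wedge\varphi_{V''}$.
\item For $g\in\UU(V)(\R)$, we have $g^*\varphi_V=\det(g)^{-1}\omega(g,1)\varphi_V$.
\item For $h\in\SL_2(\R)$, we have $h^*\varphi_V=\omega(1,h)\varphi_V$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) holds because $d\eta_j=0$ and $d(y^*Ay)=\sum y_j\eta_j$. Part (2) is clear. Part (3) holds because $g$ sends $A$ to $(g^{-1})^*Ag^{-1}$.

For (4), translation by $x\in\R$ adds $xQ$ to $A$, as required. The map $z\mapsto-1/z$ sends $A$ to $A'=-QA^{-1}Q$, as one checks at $M=1$. If $p$ is a polynomial, the Fourier transform of $p(y^*)e(y^*Ay)$ is
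\[
\det(A/i)^{-1}\,p(\mp y^*QA^{-1})\,e(y^*A'y).
\]
On the other hand, $y^*dA'=(y^*QA^{-1}dA)A^{-1}Q$. Since $n$ is even and $\det(A^{-1}Q)=\det(A/i)^{-1}$, part (4) follows.
\end{proof}

\subsection{Construction of algebraic classes}
\subsubsection{}
Through $E\subset B_r$, the space $V_r$ is a split Hermitian space of dimension $2r$. From now on, $V=V_2\oplus V_1$. Identify $V$ with $E^6$ so that $q(y)=y^*Jy/\delta$, and put $L=\cO^6$. Then $L$ is an even unimodular $\Z$-lattice, $\Gamma$ is its stabilizer in $\SU(V)(\Q)$, and $\cD_V\simeq\cH$.

Let $R$ be the $\Q$-group of pairs $(t,h)\in E^\times\times\GL_2$ with $\Nm t=\det h$. It acts in the Weil representation, and we view $\mu$ as a character of $R(\A)$ through $t$. The map $(t,h)\mapsto t^{-1}h$ identifies $R/\Gm$ with $\UU(1,1)$. In this way $\cS(V(\A))$ is a Weil representation of the unitary dual pair $\UU(V)\times\UU(1,1)$.

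\subsubsection{}\label{sss:xi}
For $\phi\in\cS(V(\A_f))$, put $\Theta(\phi)=\sum_{y\in V}\phi(y)\varphi_V(y)$. This is a closed $6$-form on $\cD_V\times\fh$. Proposition \ref{prop:form} gives $\omega(t,h)\varphi_V=(t/|t|)^6h^*\varphi_V$ for $(t,h)\in R(\R)$. By our choice of $\mu_\infty$, the family $\mu(x)\Theta(\omega(x)\phi)$, for $x\in R(\A_f)$, is therefore invariant under $R(\Q)$. Define a $4$-form on $\cD_V$ by the fibre integral
\[
\xi(\phi)=\int_{R(\Q)\backslash\fh\times R(\A_f)/\A_f^\times}\mu(x)\,\Theta(\omega(x)\phi).
\]

This is an integral over finitely many modular curves. Since $\varphi_V(0)=0$, the integrand and its derivatives are bounded near each cusp by a polynomial in $v$ and $\|M\|$ times $\exp(-cv/\|M\|)$, with $c>0$. Hence the integral converges and has moderate growth, and it is closed by Stokes' theorem. It satisfies
\begin{equation}\label{eq:equivariance}
\xi(\omega(x)\phi)=\mu(x)^{-1}\xi(\phi),\qquad
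\gamma^*\xi(\omega(\gamma,1)\phi)=\det(\gamma)^{-1}\xi(\phi)
\end{equation}
for $x\in R(\A_f)$ and $\gamma\in\UU(V)(\Q)$.

\begin{lemma}\label{lem:spherical}
Let $\rho_p$ be an irreducible representation of $\UU(V)(\Q_p)$ such that $\rho_p\boxtimes\mu_p^{-1}$ is a quotient of $\cS(V(\Q_p))$. Then $\rho_p$ has a nonzero vector fixed by the stabilizer of $L_p$.
\end{lemma}
\begin{proof}
Suppose that $p$ splits in $E$. A partial Fourier transform identifies the Weil representation with the linear action of $\GL_6\times\GL_2$ on $\cS(\Mat_{6\times2}(\Q_p))$, up to unramified twists. The character $\mu_p$ is unramified. By \cite[Th\'eor\`eme 1]{Mi}, $\rho_p$ is the Langlands quotient of an unramified principal series, and so it is spherical.

Suppose that $p$ does not split. By Howe duality \cite{GT}, $\rho_p$ is unique up to isomorphism. The pair is in the stable range, since $V$ has Witt index $3\geq2$. By Li's theorem \cite{Li}, the form
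\[
(\phi,\phi')=\int_{R(\Q_p)/\Q_p^\times}\langle\omega(x)\phi,\phi'\rangle\,\mu(x)\,dx
\]
converges, and the quotient of $\cS(V(\Q_p))$ by its radical is irreducible. This quotient is thus $\rho_p$. It suffices to show that $(\phi_0,\phi_0)\neq0$ for the indicator function $\phi_0$ of $L_p$.

The image $K_p$ of $R(\Z_p)$ fixes $\phi_0$, and $\mu$ is trivial on it. Give $K_p$ and $L_p$ volume one. The double cosets of $K_p$ are represented by the elements $x_k=(t_k,\diag(1,p^k))$, where $k\geq0$ and $\Nm t_k=p^k$; if $p$ is inert, then $k$ is even. For $k\geq1$ the double coset has volume $(p+1)p^{k-1}$. Also
\[
\langle\omega(x_k)\phi_0,\phi_0\rangle=p^{3k}\operatorname{vol}(t_kL_p)=p^{-3k}.
\]
Therefore
\[
|(\phi_0,\phi_0)|\geq1-\sum_{k\geq1}(p+1)p^{-2k-1}=1-\frac1{p(p-1)}>0.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:xi}
Let $\phi\in\cS(V(\A_f))$, and let $\Gamma'\subset\SU(V)(\Q)$ be a neat congruence subgroup fixing $\phi$. Then the class of $\xi(\phi)$ in $H^4(\Gamma'\backslash\cD_V,\C)$ is algebraic.
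\end{thm}
\begin{proof}
Put
\[
\mathbf H=\varinjlim_{K'}H^4\bigl(\UU(V)(\Q)\backslash\cD_V\times\UU(V)(\A_f)/K',\C\bigr).
\]
By Lemma \ref{lem:H4} this is $L^2$ cohomology, and so it is a semisimple admissible $\UU(V)(\A_f)$-module. The algebraic classes form a submodule.

Let $K_L$ be the stabilizer of $L\otimes\widehat\Z$, and let $K_L^1$ be its determinant one subgroup. The group $\det K_L$ contains $u/\bar u$ for all $u\in\widehat\cO^\times$. Strong approximation, Hilbert's Theorem 90 and class number one then give $\UU(V)(\A_f)=\UU(V)(\Q)K_L$. Since $K_L$ normalizes $K_L^1$, a class fixed by $K_L^1$ is $\Gamma$-invariant on each connected component. Such a class is algebraic by Theorem \ref{thm:alg}.

Choose a smooth character $\lambda$ of the norm one finite ideles of $E$, with $\lambda(t)=t$ for $t\in E$ of norm one. By \eqref{eq:equivariance}, the family $g\mapsto\lambda(\det g)\,\xi(\omega(g,1)\phi)$ defines a class in $\mathbf H$. The resulting map $\cS(V(\A_f))\to\mathbf H$ is equivariant up to the twist $\lambda\circ\det$. Its image is a direct sum of irreducible modules. By \eqref{eq:equivariance} and Lemma \ref{lem:spherical}, each of these has a nonzero $K_L^1$-fixed vector, and hence consists of algebraic classes. Restrict to the component $g=1$, and push forward to level $\Gamma'$.
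\end{proof}

\section{Proof of main result: non-special cycles for Yoshida lifts}\label{sec:proof}
\subsection{Archimedean calculations}
\subsubsection{}
For $r=1,2$ we have $V_r(\R)\simeq\C\otimes\R^{2r}$. Here $G_r^1(\R)=\Sp_{2r}(\R)$ acts on the second factor, and the Hermitian form is $i$ times the symplectic form. Let $\cD_r\subset\cD_{V_r}$ be the symmetric space of $G_r^1$. Then $\cD_2\times\cD_1$ is a complex submanifold of $\cD_V$. We take $\cD_r$, with the induced complex structure, as the identity component of the Shimura datum of $G_r$.

Choose conjugate bases for the positive and negative parts of $V_r(\R)$, and write $y^*=(a,b)$ with $a,b\in\C^r$. The group $\UU(r)$ acts on $a$ and $b$ by mutually dual standard representations. At the base point of $\cD_r\times\fh$,
\[
y^*dA=(a\,dz+ib\,d\overline Z,\ \ ia\,dZ-b\,d\bar z).
\]
Here $dZ$ is a symmetric matrix whose entries span either the $(1,0)$-forms or the $(0,1)$-forms on $\cD_r$.

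Write the part of $\varphi_{V_r}$ of degree one along $\fh$ as $dz\wedge\varphi_r^++d\bar z\wedge\varphi_r^-$. Up to nonzero constants and the Gaussian $e^{-2\pi y^*y}$, we have
\begin{equation}\label{eq:components}
\varphi_1^+=a^2\,dZ,\qquad
\varphi_2^+=\bigl(a_1(b\,d\overline Z)_2-a_2(b\,d\overline Z)_1\bigr)\wedge(a\,dZ)_1\wedge(a\,dZ)_2.
\end{equation}
The form $\varphi_r^-$ is obtained by exchanging $(a,dZ)$ with $(b,d\overline Z)$. So the two signs correspond to the two Hodge types $(r,r-1)$ and $(r-1,r)$.

\subsubsection{}
Let $\sigma$ be an irreducible cuspidal representation of $G_r(\A)$ with $\sigma_\infty$ the generic discrete series. For $\epsilon=\pm$, let $\sigma^\epsilon\simeq\sigma_f$ be the space of harmonic $(2r-1)$-forms attached to $\sigma$ whose type is complementary to that of $\varphi_r^\epsilon$. For $\alpha\in\sigma^\epsilon$ and $\phi\in\cS(V_r(\A_f))$, put
\[
F_{\alpha,\phi}=\theta_{\phi\otimes\varphi_r^\epsilon}(\alpha),
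\]
where $\varphi_r^\epsilon$ and $\alpha$ are contracted by the wedge product. This is an automorphic form on $H_r(\A)$. It has weight $(2r,2\epsilon)$ under $\UU(1)\times\SO(2)$.

\begin{prop}\label{prop:fill}
Let $\tau=\tau_1\boxtimes\tau_2$ be a cuspidal representation of $H_r(\A)$ whose archimedean factors are the discrete series of weights $2r$ and $2$. Suppose that the theta lift of $\sigma$ has nonzero projection to $\tau$. Then, for each $\epsilon$, the span of the $F_{\alpha,\phi}$ contains every vector of $\tau$ of weight $(2r,2\epsilon)$.
\end{prop}
\begin{proof}
The span is stable under $H_r(\A_f)$. By strong multiplicity one, a Hecke operator carries any given automorphic form to its projection to $\tau$. Since $\tau_f$ is irreducible, it suffices to find one $F_{\alpha,\phi}$ with nonzero projection.

Fix finite components for which the projection gives a nonzero equivariant map
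\[
l:\cS(V_r(\R))\otimes\sigma_\infty\longrightarrow\tau_\infty.
\]
Compose $l$ with the projection to the constituent of $\tau_\infty|_{\SL_2\times\SL_2}$ with extreme weight $(2r,2\epsilon)$. The composite $l'$ is nonzero because $\tau_\infty$ is irreducible. So $l'$ is nonzero for one of the two constituents $\sigma_0$ of $\sigma_\infty|_{\Sp_{2r}}$.

Let $\kappa$ be the lowest $\UU(r)$-type of $\sigma_0^\vee$. It is $\pm2$ if $r=1$, and $(3,-1)$ or $(1,-3)$ if $r=2$. For the pair $(\Sp_{2r}(\R),\operatorname{O}(2,2))$, the degree of a $\UU(r)$-type $(m_i)$ is $\sum|m_i|$. Thus $\kappa$ has degree $2r$, which is minimal among the types of $\sigma_0^\vee$. By \cite[\S4]{Ho}, the maximal $\sigma_0^\vee$-isotypic quotient of the Weil representation is generated by the $\kappa$-isotypic vectors of this degree. Hence $l'$ is nonzero on $W\otimes\kappa^\vee$, for some copy $W$ of $\kappa$ consisting of the Gaussian times polynomials of degree at most $2r$. We may assume that $\UU(1)\times\SO(2)$ acts on $W$ by a character.

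The $\UU(1)$-weight of a monomial is its degree in $\bar y$ minus its degree in $y$. On $W$ this weight is at least $2r$, so the polynomials are homogeneous of degree $2r$ in $(a,b)$. On polynomials of bidegree $(i,j)$, the group $\SO(2)$ acts with weight $i-j$. The centre of $\UU(r)$ acts with the same weight, up to a fixed sign. Since $\kappa$ has central weight $\pm2$, and the $\SO(2)$-weight has sign $\epsilon$, we get $i-j=2\epsilon$. So $W$ is the Cartan component of $\operatorname{Sym}^i(a)\otimes\operatorname{Sym}^j(b)$, which occurs exactly once.

The form $\varphi_r^\epsilon$ has nonzero component in $W$. For $r=1$ this is clear from \eqref{eq:components}. For $r=2$, the complement of $W$ consists of multiples of $a_1b_1+a_2b_2$. These vanish at $a=(1,0)$, $b=(0,1)$, whereas $\varphi_2^+$ takes the value $d\overline Z_{22}\wedge dZ_{11}\wedge dZ_{12}$ there. The same argument applies to $\varphi_2^-$.

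The spaces of forms of types $(r,r-1)$ and $(r-1,r)$ at the base point are multiplicity free under $\UU(r)$, and they are dual under the wedge product. So the contraction of $\varphi_r^\epsilon$ with the archimedean component of $\alpha$ is a nonzero multiple of the invariant tensor in $W\otimes\kappa^\vee$. As $l'$ is $\UU(r)$-invariant and nonzero on $W\otimes\kappa^\vee$, it is nonzero on this tensor.
\end{proof}

\subsection{The seesaw identity}
\subsubsection{}
Let $S^\circ$ and $Y^\circ$ be the identity components of the Shimura varieties of $G_2$ and $G_1$, at sufficiently small levels. The inclusion $G_2^1\times G_1^1\subset\SU(V)$ gives a morphism from $S^\circ\times Y^\circ$ to an arithmetic quotient of $\cD_V$.

\begin{prop}\label{prop:nonzero}
Let $\sigma$ be an irreducible cuspidal representation of $G(\A)$ whose bilinear Petersson pairing with $\Pi$ is nonzero, and let $\epsilon=\pm$. Then there are $\alpha\in\sigma^\epsilon$, $\beta\in\pi_2^{-\epsilon}$ and $\phi\in\cS(V(\A_f))$ such that
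\[
\int_{S^\circ\times Y^\circ}\xi(\phi)\wedge\alpha\wedge\beta\neq0.
\]
Moreover, for $\beta\in\pi_2^{-\epsilon}$, this integral vanishes if $\alpha$ is replaced by a cuspidal harmonic $3$-form of any other Hodge type.
\end{prop}
\begin{proof}
Take $\phi=\phi_2\otimes\phi_1$. By Proposition \ref{prop:form}(2), the restriction of $\Theta(\phi)$ is the wedge product of the theta forms of $V_2$ and $V_1$. The bounds in (\ref{sss:xi}) allow us to integrate over $S^\circ$ and $Y^\circ$ first. Each integration leaves a $1$-form on $\fh$. For $\beta$ it is a multiple of $d\bar z$ if $\epsilon=+$, and of $dz$ if $\epsilon=-$. So only $\varphi_2^\epsilon$ contributes, which proves the last assertion.

By Proposition \ref{prop:form} and strong approximation for $G_r^1$, the coefficients of the two $1$-forms in an invariant frame are the restrictions of $F_{\alpha,\phi_2}$ and $F_{\beta,\phi_1}$ to $R(\A)\subset H_r^0(\A)$. Hence, up to a nonzero constant,
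\begin{equation}\label{eq:seesaw}
\int_{S^\circ\times Y^\circ}\xi(\phi)\wedge\alpha\wedge\beta
=\int_{[R/\Gm]}\mu(t)\,F_{\alpha,\phi_2}(t,h)\,F_{\beta,\phi_1}(t,h)\,d(t,h).
\end{equation}

By (\ref{sss:lifts}), the lift of $\sigma$ has nonzero projection to $\pi_1^D\boxtimes\pi_2^\vee$, and the lift of $\pi_2$ has nonzero projection to $\pi_2^\vee\boxtimes\pi_2$. By Propositions \ref{prop:yoshida} and \ref{prop:fill}, it now suffices to show that
\begin{equation}\label{eq:four}
\int_{[R/\Gm]}\mu(t)\,f_1(t)f_3(t)\,f_2(h)f_4(h)\,d(t,h)\neq0
\end{equation}
for some $f_1\in\pi_1^D$ and $f_3\in\pi_2^\vee$ of weights $4$ and $2$, and some $f_2\in\pi_2^\vee$ and $f_4\in\pi_2$ of weights $2\epsilon$ and $-2\epsilon$.

The integral $\int_{[\SL_2]}(f_2f_4)(h_1h)\,dh_1$ is a nonzero constant times
\[
\sum_\chi\chi(\det h)\int_{[\PGL_2]}f_2f_4\cdot(\chi\circ\det),
\]
where $\chi$ runs over the characters with $\pi_2\otimes\chi\simeq\pi_2$. There is at most one nontrivial $\chi$. If it exists, choose $f_2$ linearly independent from $f_2\cdot(\chi\circ\det)$. This is possible because multiplication by $\chi\circ\det$ does not commute with $\GL_2(\A_f)$. In either case we can choose $f_4$ so that the term $\chi=1$ is the only nonzero one.

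Then \eqref{eq:four} is a nonzero multiple of $\int_{[T]}\mu f_1f_3$. This can be made nonzero by Proposition \ref{prop:toric}, with $(w,w')=(4,2)$ and $\mu'=\mu$.
\end{proof}

\subsection{Cohomological span of the cycles}
\subsubsection{}
Let $\cN_K\subset H^3(S_K,\C)$ be the sum of the images of the maps \eqref{eq:expected}, over all projective modular curves $Y$ and all cycles $Z$ of codimension two on $S_K\times Y$. By specialization, it is enough to use cycles over $\overline\Q$. Each $Z$ extends over a smooth compactification of $S_K$, so $\cN_K\subset H^3_{\rm cusp}(S_K)$ by (\ref{sss:cusp}). The limit $\cN=\varinjlim\cN_K$ is a $G(\A_f)$-module, and pushing forward cycles shows that $\cN^K=\cN_K$.

\begin{thm}\label{thm:main}
For every neat $K$, we have $H^3(S_K,\C)[\Pi]\subset\cN_K$. The left side is nonzero for small $K$.
\end{thm}
\begin{proof}
The second claim follows from Proposition \ref{prop:yoshida}. For the first, let $\cN^\perp$ be the orthogonal complement of $\cN$ in $\varinjlim H^3_{\rm cusp}(S_K)$. The pairing is perfect at each level, so it suffices to show that $\cN^\perp$ is orthogonal to the classes attached to $\Pi$.

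Suppose that it is not. Then the projection of $\cN^\perp$ to one of the types $(2,1)$, $(1,2)$ is not orthogonal to these classes. This projection is a semisimple $G(\A_f)$-module. So it contains $\sigma^\epsilon$, for some sign $\epsilon$ and some irreducible cuspidal $\sigma$ which pairs nontrivially with $\Pi$. Take $\alpha$, $\beta$ and $\phi$ as in Proposition \ref{prop:nonzero}, and lift $\alpha$ to $\widetilde\alpha\in\cN^\perp$. By the last assertion of that proposition,
\[
\int_{S^\circ\times Y^\circ}\xi(\phi)\wedge\widetilde\alpha\wedge\beta\neq0.
\]
By Theorem \ref{thm:xi}, the pullback of $\xi(\phi)$ to $S^\circ\times Y^\circ$ is a linear combination of cycle classes. Let $Z$ be the closure of this combination in $S^\circ\times Y$, where $Y$ is the compactified modular curve. By (\ref{sss:cusp}), the integral is the pairing of $\widetilde\alpha$ with $Z_*\beta\in\cN$, up to sign. This contradicts $\widetilde\alpha\in\cN^\perp$.
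\end{proof}

Since $\cN_K$ is finite-dimensional, finitely many cycles suffice, and they may be pulled back to a common modular curve. This proves Theorem \ref{intro:main}.

\begin{proof}[Proof of Corollary \ref{intro:tate}]
The image of $Z_{i*}$ is supported on the projection of $Z_i$ to $S_K$, which has dimension at most two. This proves the first claim.

For the second, let $Y'$ be a disjoint union of $s$ copies of $Y$. View $(Z_i)$ as a single cycle $Z$ on $S_K\times Y'$, defined over a finite Galois extension $k'$ of $k$. By Theorem \ref{intro:main}, the given class lies in the image of
\[
Z_*\otimes1:H^1(Y')\otimes H^1(C)(1)\longrightarrow H^3(S_K)\otimes H^1(C)(2).
\]
By Faltings' theorems \cite{Fa}, the source is a semisimple $\Gal(\overline\Q/k')$-module, and its invariants are spanned by divisor classes. So the given class is the image of a combination of divisors on $Y'\times C$. Compose these divisors with $Z$, and average over $\Gal(k'/k)$.
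\end{proof}

\end{document}
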